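\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Finf}{\mathrm F_\infty}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
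\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Tcan}{T_{\mathrm{can}}}

\title[Centralisers and free-by-cyclic groups]
{Centralisers in $\Out(F_n)$ and\\ automorphisms of free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finitely generated free group and let $\phi\in\Aut(F)$. We prove that the centraliser of $\phi$ in $\Aut(F)$, and that of its outer class in $\Out(F)$, are of type $\Finf$. In particular they are finitely presented. We prove the same for $\Aut(M)$ and $\Out(M)$, where
\[
M=F\rtimes_\phi\Z
\]
is the suspension. To our knowledge, even finite generation was known only for special classes of $\phi$.

We adapt the scheme by which Martino solved the conjugacy problem in suspensions of one-ended hyperbolic groups. The suspension acts acylindrically on a tree which is preserved by the relevant automorphisms. The requirement that an automorphism fix a given subgroup then separates into independent requirements at the vertices, up to an error lying in a finite product of virtually abelian edge groups. This gives an induction, which ends at suspensions with non-trivial centre.
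\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement and outline}

The centraliser of a mapping class of a compact surface can be read off from its Nielsen--Thurston decomposition, and is finitely presented. No comparable description is available in $\Out(F_n)$, and it has been an open problem whether centralisers there are always finitely generated. The same problem arises for the outer automorphism group of a free-by-cyclic group; see Andrew--Martino \cite{AM22,AM24} for the background to both.

We answer both questions positively. Recall that a group is of \emph{type $\Finf$} if it has a classifying space with finitely many cells in each dimension. Such a group is finitely presented.

\begin{theorem}\label{thm:centralisers}
Let $F$ be a finitely generated free group, and let $\phi\in\Aut(F)$ have outer class $\Phi$. Then $C_{\Out(F)}(\Phi)$ and $C_{\Aut(F)}(\phi)$ are of type $\Finf$.
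\end{theorem}

\begin{theorem}\label{thm:out}
Let $M=F\rtimes_\phi\Z$, where $F$ is a finitely generated free group. Then $\Out(M)$ and $\Aut(M)$ are of type $\Finf$.
\end{theorem}

Groups act on the left, and $\ad_g(x)=gxg^{-1}$. We write
\[
M=\langle F,t \ :\ txt^{-1}=\phi(x),\ x\in F\rangle .
\]
More generally, a \emph{suspension} will mean a group $M$ with a non-zero \emph{height homomorphism} $\chi:M\to\Z$ whose kernel $F$, the \emph{fibre}, is free of finite rank, possibly zero. The \emph{rank} of $M$ is the rank of $F$. Its \emph{monodromy} is the outer automorphism of $F$ induced by an element of least positive height. We call $M$ \emph{finite-outer} if the monodromy has finite order.

Both theorems are special cases of a relative statement, which is the one suited to induction.

\begin{definition}\label{def:O}
Let $G$ be a group, let $\cH=(H_1,\ldots,H_k)$ be a finite, possibly empty, family of subgroups, and let $\xi$ be a homomorphism from $G$ to an abelian group. We denote by
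\[
O(G;\cH,\xi)\leq\Out(G)
\]
the group of classes having a representative $\alpha$ such that $\xi\circ\alpha=\xi$ and, for each $i$, $\alpha$ agrees on $H_i$ with $\ad_{a_i}$ for some $a_i\in\ker\xi$.

A suspension $M$ is \emph{good} if $O(M;\cH,\xi)$ is of type $\Finf$ for every $\cH$ and for both $\xi=0$ and $\xi=\chi$.
\end{definition}

\begin{theorem}\label{thm:main}
Every suspension is good.
\end{theorem}

The groups $O(G;\cH,0)$ are the McCool groups of Guirardel--Levitt \cite{GLMcCool}. The choice $\xi=\chi$ is the one which detects centralisers.

Several cases were already understood. The centraliser in $\Out(F)$ of a finite order element is of type VF, that is, it virtually has a finite classifying space \cite{KrsticVogtmann}. The centraliser of a fully irreducible element is virtually cyclic \cite{BFH97}; see \cite{FMS} for irreducible elements. Rodenhausen--Wade \cite{RW} treated Dehn twists, and Andrew--Martino \cite{AM24} proved that the centraliser of any linearly growing element is of type VF. Finite generation of $\Out(M)$ is due to Bogopolski--Martino--Ventura \cite{BMV} in rank two, and to Andrew--Martino \cite{AM22} in rank three and for linear growth. Our results place no restriction on rank or growth.

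The proof is modelled on Martino's solution of the conjugacy problem in suspensions of one-ended hyperbolic groups \cite{Martino}, which in turn develops Pr\'eaux's argument for three-manifolds. We take three ideas from \cite{Martino}:
\begin{enumerate}[(i)]
\item pieces of the suspension which share a central element should be gathered together, giving a tree which is acylindrical and invariant under automorphisms;
\item at a finite-outer piece, the height homomorphism reduces everything to the hyperbolic central quotient;
\item along the axis of a hyperbolic element, the problems at different vertices interact only through a finite product of virtually abelian edge groups.
\end{enumerate}
In \cite{Martino} the third point makes the local solution sets rational, so that they can be intersected effectively. For us the solution sets are groups. The third point then says that the global group is obtained from a \emph{direct product} of local groups by virtually polycyclic extensions, and these preserve finiteness properties. This is Proposition~\ref{prop:reduction}, the main new step. It permits members of $\cH$ which are not elliptic. That is essential, because the edge groups at one level of the induction are usually hyperbolic at the next.

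The remaining ingredients have clear precedents. Our framed automorphisms and their gluing are a form of Levitt's description of the automorphisms of a graph of groups \cite{Levitt}. The invariant tree for linear growth, and the use of equivariant McCool groups at its vertices, are due to Andrew--Martino \cite{AM22}. For higher polynomial growth we start from the acylindrical splittings of Kudlinska--Valiunas \cite{KV}, and obtain a tree closely related to the canonical splittings of Guirardel--Horbez \cite{GH}. Exponential growth is reduced to polynomial growth by relative hyperbolicity and \cite{GLAut}, as in \cite{AM22} and in the work of Dahmani--Touikan \cite{DT} on the conjugacy problem in $\Out(F)$.

Section~\ref{sec:finite} introduces framings and deals with finite outer monodromy. Section~\ref{sec:machinery} proves the abstract reduction. In Section~\ref{sec:tree} we construct the invariant tree for polynomial monodromy. Section~\ref{sec:verification} checks the hypotheses of the reduction, first for polynomial and then for exponential growth, and deduces the theorems above.

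\subsection{Finite classifying spaces and other fibres}

It is natural to ask whether all centralisers in $\Out(F)$ are of type VF. We obtain only that they are virtually of type FP (Corollary~\ref{cor:extra}). Our induction passes to quotient groups, and we do not control Wall's finiteness obstruction there.

One may also ask about torsion-free hyperbolic fibres. This would require versions of Theorems~\ref{thm:BFH} and~\ref{thm:KV} in that setting, and we do not pursue it. Nor do we give an algorithm for computing presentations.

\begin{remark}[Conventions]
We use the following facts about type $\Finf$ without comment; see \cite{Bieri} and \cite[\S7.2]{Geoghegan}. It is unaffected by passing to a subgroup or overgroup of finite index. It holds for virtually polycyclic groups and for finitely generated free groups. If $N\lhd G$ is of type $\Finf$, then $G$ is of type $\Finf$ if and only if $G/N$ is.

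Trees are simplicial and actions are without inversions. An action is \emph{non-trivial} if it has no global fixed point. It is \emph{acylindrical} if all sufficiently long segments have trivial pointwise stabiliser. An automorphism $\alpha$ of $G$ \emph{preserves} the $G$-tree $T$ if there is an automorphism $f$ of $T$ with $f(gx)=\alpha(g)f(x)$ for all $g$ and $x$. We write $G_\sigma$ for the stabiliser of $\sigma$.
\end{remark}

\section{Framings and finite outer monodromy}\label{sec:finite}
\subsection{Subgroups of a suspension}

Let $M$ be a suspension with fibre $F$, and let $\xi\in\{0,\chi\}$. Call $L\leq M$ \emph{tame} if $L\cap F$ is finitely generated. In that case $L$ and $L\cap\ker\xi$ are of type $\Finf$. A virtually abelian subgroup of $M$ meets $F$ in a cyclic group. It is therefore tame, and is cyclic, $\Z^2$ or the Klein bottle group.

\begin{lemma}\label{lem:tame}
The centraliser $C_M(H)$ of any subgroup $H\leq M$ is tame.
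\end{lemma}

\begin{proof}
If $H\cap F\neq1$, then $C_F(H)$ is cyclic. Otherwise $H=\langle h\rangle$ is cyclic, and $C_F(H)$ is the fixed subgroup of the automorphism $\ad_h$ of $F$. This is finitely generated by Gersten's theorem \cite{Gersten}.
\end{proof}

\begin{lemma}\label{lem:noetherian}
To prove that $M$ is good, it is enough to consider families of non-trivial finitely generated subgroups.
\end{lemma}

\begin{proof}
Trivial subgroups impose no condition. By \cite[Theorem~1.1]{KV}, $M$ is equationally Noetherian: every system of equations in finitely many variables is equivalent over $M$ to a finite subsystem. Let $x$ be a finite generating tuple of $M$ and let $H\leq M$. For $h\in H$ choose a word $w_h$ with $w_h(x)=h$. The system
\[
w_h(X)=Y\,w_h(X')\,Y^{-1}\qquad(h\in H)
\]
is equivalent to the subsystem indexed by a finite set $S\subseteq H$. Substituting $X=\alpha(x)$, $X'=x$ and $Y=a$ shows that $\alpha$ agrees with $\ad_a$ on $H$ whenever it does so on $S$. Thus $H$ may be replaced by $\langle S\rangle$.
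\end{proof}

\subsection{Framed automorphisms}

It is convenient to remember the conjugators in Definition~\ref{def:O}.

\begin{definition}
Let $\Omega$ be a non-empty $G$-set with finitely many orbits. A \emph{framed endomorphism} is a pair $(\alpha,a)$, where $\alpha$ is an endomorphism of $G$ and $a:\Omega\to G$ satisfies
\begin{equation}\label{eq:frame}
a(g\omega)=\alpha(g)\,a(\omega)\,g^{-1}\qquad(g\in G,\ \omega\in\Omega).
\end{equation}
\end{definition}

Taking $g\in G_\omega$ shows that $\alpha$ agrees with $\ad_{a(\omega)}$ on $G_\omega$. Conversely, a choice of $a(\omega)$ with this property, for one $\omega$ in each orbit, extends uniquely to a solution of \eqref{eq:frame}.

Framed endomorphisms form a monoid under the product
\begin{equation}\label{eq:product}
(\alpha,a)(\beta,b)=\bigl(\alpha\beta,\ \omega\mapsto\alpha(b(\omega))\,a(\omega)\bigr).
\end{equation}
If $\alpha$ is an automorphism, then $(\alpha,a)$ has inverse $(\alpha^{-1},\,\omega\mapsto\alpha^{-1}(a(\omega))^{-1})$. For $g\in G$, let $\iota_g$ be the pair consisting of $\ad_g$ and the constant function $g$. Then
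\[
\iota_g(\alpha,a)=(\ad_g\alpha,\,ga),\qquad (\alpha,a)\iota_g=\iota_{\alpha(g)}(\alpha,a).
\]
So the \emph{classes} $\{\iota_g(\alpha,a):g\in G\}$ also form a monoid. We denote its group of units by $A(G,\Omega)$. It consists of the classes in which $\alpha$ is an automorphism.

The \emph{difference function} of a class is
\[
\delta(\omega,\omega')=a(\omega)^{-1}a(\omega').
\]

\begin{lemma}\label{lem:cocycle}
Passing to the difference function is a bijection from the set of classes to the set of functions $\delta:\Omega\times\Omega\to G$ satisfying
\begin{equation}\label{eq:cocycle}
\delta(\omega,\omega')\delta(\omega',\omega'')=\delta(\omega,\omega''),
\qquad
\delta(g\omega,g\omega')=g\,\delta(\omega,\omega')\,g^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Difference functions satisfy \eqref{eq:cocycle} by \eqref{eq:frame}. The function $\delta$ determines $a$ up to left multiplication by a constant, and $a$ determines $\alpha$ by \eqref{eq:frame}. This gives injectivity.

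Given $\delta$, fix $\omega_0$ and put $a(\omega)=\delta(\omega_0,\omega)$ and $\alpha(g)=a(g\omega_0)g$. Then
\[
a(g\omega)=\delta(\omega_0,g\omega_0)\,\delta(g\omega_0,g\omega)=\alpha(g)a(\omega)g^{-1}.
\]
Taking $\omega=h\omega_0$ gives $\alpha(gh)=\alpha(g)\alpha(h)$. So $(\alpha,a)$ is a framed endomorphism with difference function $\delta$.
\end{proof}

For a homomorphism $\xi:G\to B$, with $B$ abelian, let $A(G,\Omega,\xi)$ consist of the elements of $A(G,\Omega)$ with $\xi\circ\delta=0$. Equivalently, $\xi\circ a$ is constant. By \eqref{eq:frame}, this forces $\xi\circ\alpha=\xi$.

\begin{lemma}[Heights of framings]\label{lem:heights}
Let $\cH=(H_1,\ldots,H_k)$ be the stabilisers of a set of orbit representatives in $\Omega$.
\begin{enumerate}[(i)]
\item On the subgroup of $A(G,\Omega)$ where $\xi\circ\alpha=\xi$, the rule $(\alpha,a)\mapsto\xi\circ a$ defines a homomorphism to $B^k$ modulo the diagonal. Its kernel is $A(G,\Omega,\xi)$.
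\item If $G$ is finitely generated and $B$ is finite, then $O(G;\cH,\xi)$ has finite index in $O(G;\cH,0)$.
\item There is an exact sequence
\[
1\longrightarrow K\longrightarrow A(G,\Omega,\xi)\longrightarrow O(G;\cH,\xi)\longrightarrow1.
\]
If $G$ is a subgroup of a suspension, $\xi$ is the restriction of $0$ or $\chi$, and each $C_G(H_i)$ is tame, then $K$ is of type $\Finf$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi\circ\alpha=\xi$, then $\xi\circ a$ is constant on orbits by \eqref{eq:frame}, and is additive by \eqref{eq:product}. This proves (i).

Every element of $A(G,\Omega,\xi)$ has a representative with $\xi\circ a=0$, so its image in $\Out(G)$ is exactly $O(G;\cH,\xi)$. Under the hypotheses of (ii), $\Hom(G,B)$ is finite. So (i) shows that $A(G,\Omega,\xi)$ has finite index in $A(G,\Omega)$, and (ii) follows.

The kernel $K$ consists of the classes represented with $\alpha=\id$. Hence
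\[
K\cong\Bigl\{(z_i)\in\prod_i C_G(H_i)\ :\ \xi(z_1)=\cdots=\xi(z_k)\Bigr\}\Big/Z(G).
\]
Under the last hypothesis of (iii), the numerator is an extension of a cyclic group by the normal subgroup $\prod_i(C_G(H_i)\cap\ker\xi)$, which is of type $\Finf$. The group $Z(G)$ is finitely generated abelian. So $K$ is of type $\Finf$.
\end{proof}

\subsection{The finite-outer case}

The base of our induction rests on the following result.

\begin{theorem}[Bestvina--Feighn--Handel, Guirardel--Levitt]\label{thm:BFH}
Let $\Phi\in\Out(F)$ have finite order, and let $\cK$ be a finite family of finitely generated subgroups of $F$. Then $C_{\Out(F)}(\Phi)\cap O(F;\cK,0)$ is of type $\Finf$.
\end{theorem}

\begin{proof}[References]
By \cite[Corollary~1.6]{GLMcCool}, $O(F;\cK,0)$ is the group fixing each of finitely many conjugacy classes of elements. This has finite index in the group fixing the conjugacy classes of the cyclic subgroups which they generate. By \cite[Theorem~1.2]{BFH23}, the subgroup of the centraliser of a finite subgroup of $\Out(F)$ which fixes finitely many conjugacy classes of finitely generated subgroups is of type VF.
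\end{proof}

Suppose that $M$ is finite-outer of rank at least two. Normalise $\chi$ to be onto, and let $m$ be the order of the monodromy $\Phi$. As in \cite[\S2]{Martino}, the centre $Z(M)=C_M(F)$ is infinite cyclic and $\chi(Z(M))=m\Z$. The quotient $Q=M/Z(M)$ is the preimage of $\langle\Phi\rangle$ in $\Aut(F)$, so it is virtually free. The height induces $\ol\chi:Q\to\Z/m$ with kernel $F$, and
\begin{equation}\label{eq:fibreproduct}
M\cong\{(x,n)\in Q\times\Z\ :\ \ol\chi(x)\equiv n \bmod m\}.
\end{equation}

\begin{proposition}\label{prop:finite-outer}
Finite-outer suspensions are good.
\end{proposition}

\begin{proof}
Let $\cH$ consist of non-trivial finitely generated subgroups, and put $\Gamma=O(M;\cH,\xi)$. If $M$ is $\Z$ or the Klein bottle group, then $\Out(M)$ is finite. If $M=\Z^2$, then $\Gamma$ is either $\mathrm{GL}_2(\Z)$ or virtually cyclic. So assume that the rank is at least two. Let $\ol H_i$ be the image of $H_i$ in $Q$, and put $K_i=\ol H_i\cap F$. This is a finitely generated normal subgroup of finite index in $\ol H_i$. Write $\ol\cH=(\ol H_i)$ and $\cK=(K_i)$.

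The automorphisms of $Q$ which preserve $\ol\chi$ are the conjugations by those elements of $\Aut(F)$ whose outer class centralises $\Phi$. Thus $O(Q;\cK,\ol\chi)$ is the quotient of $C_{\Out(F)}(\Phi)\cap O(F;\cK,0)$ by a subgroup of the finite group $\langle\Phi\rangle$. By Theorem~\ref{thm:BFH} and Lemma~\ref{lem:heights}(ii), $O(Q;\cK,0)$ is of type $\Finf$.

We claim that $O(Q;\ol\cH,0)$ has finite index in $O(Q;\cK,0)$. It is enough to show that the conjugacy class of each inclusion $j:\ol H_i\to Q$ has finite orbit under the larger group. If $K_i=1$, this holds because $Q$ has finitely many conjugacy classes of finite subgroups. Otherwise each point of the orbit is represented by $\beta\circ j$, where $\beta\in\Aut(Q)$ is the identity on $K_i$. Such a $\beta$ preserves the normaliser $N=N_Q(K_i)$, which contains $\ol H_i$ and in which $K_i$ has finite index. If $K_i$ is cyclic, then $N$ is virtually cyclic and $\Out(N)$ is finite. If $K_i$ is non-abelian, then $\beta|_N$ is determined by its action on the finite group $N/K_i$. Indeed, when that action is trivial, $x^{-1}\beta(x)$ lies in $Z(K_i)=1$ for every $x\in N$. This proves the claim.

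Now consider $\pi:\Out(M)\to\Out(Q)$. We have
\[
O(Q;\ol\cH,\ol\chi)\leq\pi(\Gamma)\leq O(Q;\ol\cH,0).
\]
For the first inclusion, let $\beta$ preserve $\ol\chi$ and agree on $\ol H_i$ with $\ad_{a_i}$, where $a_i\in F$. Then $\beta\times\id$ restricts to an automorphism of \eqref{eq:fibreproduct} which preserves $\chi$ and agrees on $H_i$ with $\ad_{a_i}$. By Lemma~\ref{lem:heights}(ii) and the claim, $\pi(\Gamma)$ is of type $\Finf$.

Finally, an element of $\ker\pi$ is represented by an automorphism $x\mapsto x\,u(x)$ with $u\in\Hom(M,Z(M))$. Those which fix $Z(M)$ pointwise form a subgroup of index at most two, isomorphic to $\Hom(Q,\Z)$. So $\ker\pi$ is virtually polycyclic, and $\Gamma$ is of type $\Finf$.
\end{proof}

\section{The graph of groups machinery}\label{sec:machinery}
\subsection{Acylindrical actions}

\begin{lemma}\label{lem:acyl}
Let a torsion-free group $G$ act acylindrically on a tree $T$, and let $H\neq1$ be a finitely generated subgroup. Then one of the following holds.
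\begin{enumerate}[(i)]
\item $H$ is elliptic, and its fixed subtree is bounded.
\item $H$ is infinite cyclic, generated by a hyperbolic element.
\item $H$ is not elliptic, every automorphism of $T$ commuting with $H$ fixes the minimal $H$-subtree pointwise, and $C_G(H)=1$.
\end{enumerate}
In particular, if $H$ is non-cyclic and has non-trivial centre, then it is elliptic.
\end{lemma}

\begin{proof}
The elliptic case is immediate. Otherwise the minimal $H$-subtree $Y$ is the union of the axes of the hyperbolic elements of $H$. If $Y$ is a line, then $H$ acts faithfully on it by acylindricity, and torsion-freeness gives (ii).

If $Y$ is not a line, there are at least two axes. An automorphism commuting with $H$ acts on each axis by a translation. A hyperbolic automorphism of a tree has only one invariant line, so all these translations are trivial. Acylindricity then gives $C_G(H)=1$.
\end{proof}

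In particular, suppose that a finitely generated, non-cyclic, torsion-free group has a non-trivial minimal acylindrical action on $T$. Then the group has trivial centre, and an automorphism $\alpha$ preserving $T$ determines the corresponding tree automorphism $f$ uniquely.

\begin{lemma}\label{lem:splitting}
Let $M$ be a suspension of rank at least two. Let $T$ be a non-trivial minimal $M$-tree which is acylindrical or has virtually abelian edge stabilisers.
\begin{enumerate}[(i)]
\item The fibre $F$ acts minimally and cocompactly, and $\chi$ is non-zero on every vertex and edge stabiliser.
\item If the edge stabilisers are virtually abelian, then each $M_v$ is a suspension with fibre $F_v$.
\item If the edge stabilisers are cyclic, then they are infinite and meet $F$ trivially, and each $F_v$ is a proper free factor of $F$. If the monodromy of $M$ grows polynomially, so does that of $M_v$.
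\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ were elliptic, its fixed subtree would be $M$-invariant and hence equal to $T$. Either hypothesis excludes this. So $F$ has a unique minimal subtree, which is $M$-invariant and hence is $T$. The quotient $T/F$ is finite because $F$ is finitely generated. Some power of $t$ therefore preserves every $F$-orbit of vertices and edges, which proves (i).

In (ii) the groups $F_e$ are cyclic, so the groups $F_v$ are finitely generated. In (iii) the groups $F_e$ are trivial by (i), so $T$ is a free splitting of $F$. The last assertion holds because cyclically reduced length in a free factor is comparable to cyclically reduced length in $F$.
\end{proof}

\subsection{Gluing framings}

Let $G$ act cocompactly on a tree $T$ which is not a point. Let $\Omega$ be the set of edges, and let $\Omega_v$ be the set of edges at the vertex $v$. Call a class of framed endomorphisms \emph{compatible} if
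\[
\delta(e,e')\in G_v\qquad\text{whenever } e,e'\in\Omega_v.
\]
Equivalently, there is a simplicial map $f:T\to T$ which agrees with $a(e)$ on each closed edge $e$. This map is $\alpha$-equivariant by \eqref{eq:frame}, and the map of a product is the composite of the maps. So the compatible classes form a monoid. We denote its group of units by $A(G,T)$. If $\alpha$ and $f$ are both automorphisms, then the class lies in $A(G,T)$, since the inverse pair induces $f^{-1}$.

The following is essentially contained in \cite[\S2]{Levitt}.

\begin{lemma}[The gluing lemma]\label{lem:gluing}
Restricting difference functions gives an isomorphism
\[
A(G,T)\longrightarrow\prod_v A(G_v,\Omega_v),
\]
where $v$ runs over a set of orbit representatives for the vertices.
\end{lemma}

\begin{proof}
We prove the corresponding statement for monoids of classes. Suppose that, for each representative $v$, we have a function $\Omega_v\times\Omega_v\to G_v$ satisfying \eqref{eq:cocycle}. Transport these equivariantly to all vertices. For edges $e$ and $e'$, let $e=e_0,\ldots,e_r=e'$ be the edges of the segment which they span, and put
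\[
\delta(e,e')=\delta(e_0,e_1)\cdots\delta(e_{r-1},e_r).
\]
This function is equivariant. It satisfies the first identity in \eqref{eq:cocycle}, because the terms along a common leg cancel and the local identity applies at the centre of a tripod. It is the only possible extension. By Lemma~\ref{lem:cocycle}, restriction is a bijection.

Fix $v$. Every compatible class has a representative with $a(\Omega_v)\subseteq G_v$, and then $\alpha(G_v)\leq G_v$ by \eqref{eq:frame}. For such representatives, the product \eqref{eq:product} commutes with restriction to $G_v$ and $\Omega_v$. So the bijection is an isomorphism of monoids, and we pass to units.
\end{proof}

\subsection{The abstract reduction}

Let $M$ be a suspension of rank at least two, let $\cH$ be a finite family of non-trivial finitely generated subgroups, and let $\xi\in\{0,\chi\}$. Put
\[
\Gamma=O(M;\cH,\xi).
\]
Let $T$ be a non-trivial minimal acylindrical $M$-tree which is preserved by a finite index subgroup of $\Gamma$. Let $\Gamma^0$ be the finite index subgroup of all elements of $\Gamma$ which preserve $T$ and fix every oriented edge of $T/M$. For each vertex or edge $\sigma$, choosing a representative whose tree automorphism fixes $\sigma$ defines a homomorphism
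\[
\rho_\sigma:\Gamma^0\longrightarrow\Out(M_\sigma).
\]

\begin{proposition}[Abstract reduction]\label{prop:reduction}
In this situation, suppose:
\begin{enumerate}[(i)]
\item $\rho_e(\Gamma^0)$ is virtually polycyclic for every edge $e$;
\item either every $H_i$ is elliptic, or every edge stabiliser is virtually abelian;
\item for each vertex $v$, either
\begin{enumerate}[(a)]
\item $M_v$ is a good suspension with respect to the restriction of $\chi$, or
\item $\rho_v(\Gamma^0)$ is finite, and $C_{M_v}(M_e)$ is abelian for every edge $e$ at $v$.
\end{enumerate}
\end{enumerate}
Then $\Gamma$ is of type $\Finf$.
\end{proposition}

\begin{proof}
Let $\Gamma^1\leq\Gamma^0$ be the intersection of the kernels of the $\rho_e$. There are finitely many orbits of edges, so by (i) it suffices to show that $\Gamma^1$ is of type $\Finf$.

\medskip
\noindent\emph{Step 1: passing to framings.}
Orient the edges of $T$ invariantly under $M$. If $H_i$ is elliptic, its fixed subtree is bounded, so it has a central vertex or a central edge. Let $v_i$ be that vertex, or the initial vertex of that edge. Every orientation-preserving automorphism of $T$ which commutes with $H_i$ fixes $v_i$. In particular,
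\begin{equation}\label{eq:centraliser}
C_M(H_i)\leq M_{v_i}.
\end{equation}
Attach to $v_i$ a new terminal edge $\omega_i$ with stabiliser $H_i$, together with its translates, indexed by $M/H_i$. Do this for each elliptic $H_i$, and call the resulting tree $T^+$. Let $\widehat\Gamma$ be the preimage of $\Gamma$ under $A(M,T^+)\to\Out(M)$.

We claim that the image of $\widehat\Gamma$ is $\Gamma^1$. The image lies in $\Gamma^1$, because $f$ agrees with $a(e)$ on $e$ and $\alpha$ agrees with $\ad_{a(e)}$ on $M_e$. Conversely, let $\alpha$ represent an element of $\Gamma^1$, with tree automorphism $f$. For one edge $e$ in each orbit of $T$, the triviality of $\rho_e$ provides an element $a(e)$ with these two properties. For elliptic $H_i$, choose $a(\omega_i)$ so that $\alpha$ agrees with $\ad_{a(\omega_i)}$ on $H_i$. Then $a(\omega_i)^{-1}f$ commutes with $H_i$ and preserves the orientation, so $f(v_i)=a(\omega_i)v_i$. Extending $a$ by \eqref{eq:frame} gives a compatible pair. Its map on $T^+$ extends $f$ and permutes the new edges, so the pair represents an element of $A(M,T^+)$. This proves the claim.

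Since $Z(M)=1$, an element of the kernel of $\widehat\Gamma\to\Gamma^1$ has a unique representative with $\alpha=\id$. Then $f$ is the identity on $T$, so $a(e)\in Z(M_e)$ for each edge $e$ of $T$, while $a(\omega_i)\in C_M(H_i)$. By \eqref{eq:centraliser}, every such choice on orbit representatives occurs. The kernel is therefore isomorphic to
\[
\prod_{e\in T/M}Z(M_e)\times\prod_{H_i\text{ elliptic}}C_M(H_i).
\]
This is of type $\Finf$ by Lemma~\ref{lem:tame}. So it suffices to show that $\widehat\Gamma$ is of type $\Finf$.

\medskip
\noindent\emph{Step 2: the error in the edge groups.}
Suppose that $H_i$ is not elliptic, and let $Y_i\subseteq T$ be its minimal subtree. Consider the pairs $(\alpha,a)$ which represent elements of $\widehat\Gamma$ and have $\alpha|_{H_i}=\id$. They form a group $B_i$ mapping onto $\widehat\Gamma$. Their tree automorphisms commute with $H_i$. Let $B_i^0\leq B_i$ be the subgroup fixing $Y_i$ pointwise. By acylindricity, $B_i^0$ injects into $\widehat\Gamma$.

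Its image has finite index. In case (iii) of Lemma~\ref{lem:acyl} we have $B_i^0=B_i$. Otherwise $H_i=\langle h\rangle$ and $Y_i$ is a line, on which $B_i$ acts by translations with kernel $B_i^0$. The pair $\iota_h\in B_i$ translates non-trivially, so $B_i^0\langle\iota_h\rangle$ has finite index in $B_i$. Since $\iota_h$ is trivial in $\widehat\Gamma$, the assertion follows. We identify $B_i^0$ with its image.

For $(\alpha,a)\in B_i^0$ and an edge $e$ of $Y_i$, we have $a(e)\in M_e$. For a second element $(\beta,b)\in B_i^0$, the product \eqref{eq:product} takes at $e$ the value
\[
\alpha(b(e))\,a(e)=a(e)b(e)a(e)^{-1}\,a(e)=a(e)b(e).
\]
Choose edges $e_1,\ldots,e_r$ representing the finitely many $H_i$-orbits in $Y_i$. We obtain a homomorphism
\[
\lambda_i:B_i^0\longrightarrow M_{e_1}\times\cdots\times M_{e_r},
\qquad(\alpha,a)\longmapsto\bigl(a(e_1),\ldots,a(e_r)\bigr).
\]
By hypothesis (ii), the target is finitely generated and virtually abelian. By \eqref{eq:frame}, a pair in $\ker\lambda_i$ has $a=1$ on all of $Y_i$. Conversely, a pair with $a=1$ on $Y_i$ fixes $Y_i$ pointwise and, again by \eqref{eq:frame}, has $\alpha|_{H_i}=\id$. So $\ker\lambda_i$ consists exactly of the elements of $\widehat\Gamma$ for which $\delta(e,e')=1$ for all edges $e,e'$ of $Y_i$.

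Let $\Lambda$ be the set of all elements of $A(M,T^+)$ satisfying
\begin{equation}\label{eq:strict}
\xi\circ\delta=0,\qquad \delta(e,e')=1\ \text{ whenever $e$ and $e'$ lie in a common $Y_i$}.
\end{equation}
Every such element lies in $\widehat\Gamma$. Indeed, take a representative with $\xi\circ a=0$. It preserves $\xi$, and agrees on $H_i$ with conjugation by $a(\omega_i)$ or by the constant value of $a$ on $Y_i$.

Thus $\Lambda$ is the intersection of the kernels of the $\lambda_i$ and of the height homomorphism in Lemma~\ref{lem:heights}(i). It is normal in the finite index subgroup $\widehat\Gamma\cap\bigcap_iB_i^0$ of $\widehat\Gamma$, with finitely generated virtually abelian quotient. So it suffices to show that $\Lambda$ is of type $\Finf$.

\medskip
\noindent\emph{Step 3: the local groups.}
Since $T^+$ and the $Y_i$ are connected, the conditions \eqref{eq:strict} need only be checked on pairs of adjacent edges. For a vertex $v$ of $T$, let $\Omega_v$ be the set of edges of $T^+$ at $v$. Let $\ol\Omega_v$ be its quotient by the equivalence relation generated by identifying two edges which lie in a common translate of some $Y_i$. This is an $M_v$-set with finitely many orbits. A framing over $\Omega_v$ has $\delta=1$ on equivalent edges exactly when it factors through $\ol\Omega_v$. Each new vertex of $T^+$ has a single incident edge, so its local group is trivial. Lemma~\ref{lem:gluing} and the equivariance of $\delta$ therefore give
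\[
\Lambda\cong\prod_{v\in T/M}A(M_v,\ol\Omega_v,\xi).
\]

In case (iii)(a), the factor at $v$ is of type $\Finf$ by Lemma~\ref{lem:heights}(iii), using Lemma~\ref{lem:tame} for the suspension $M_v$.

In case (iii)(b), the image of this factor in $\Out(M_v)$ lies in $\rho_v(\Gamma^0)$, so it is finite. Let $S$ be the stabiliser of a point of $\ol\Omega_v$. If $S$ contains the stabiliser of an edge of $T$ at $v$, then $C_{M_v}(S)$ is abelian. Otherwise the point is a translate of some $\omega_i$, and $C_{M_v}(S)=C_M(S)$ by \eqref{eq:centraliser}. In both cases $C_{M_v}(S)$ is tame, and Lemma~\ref{lem:heights}(iii) again shows that the factor is of type $\Finf$.
\end{proof}

\begin{remark}
The kernel of a homomorphism from a group of type $\Finf$ to $\Z$ need not be finitely generated. So it matters that the argument runs upwards, from the smallest group $\Lambda$. This is why Definition~\ref{def:O} requires the conjugators to lie in $\ker\xi$.
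\end{remark}

\section{The invariant tree for polynomial monodromy}\label{sec:tree}
\subsection{The invariant-tree theorem}

In this section we prove the following.

\begin{theorem}[Invariant tree]\label{thm:tree}
Let $M$ be a suspension whose monodromy grows polynomially and has infinite order. Then there is a non-trivial minimal acylindrical $M$-tree, preserved by a finite index subgroup of $\Out(M)$, of one of the following two kinds.
\begin{enumerate}[(a)]
\item The edge stabilisers are infinite cyclic. Each vertex stabiliser is a suspension of smaller rank with polynomially growing monodromy.
\item The edge stabilisers are virtually $\Z^2$. Each vertex stabiliser is a finite-outer suspension, and every edge has an endpoint whose stabiliser has rank at least two.
\end{enumerate}
\end{theorem}

We start from splittings which need not be invariant. An element of $\Out(F)$ is \emph{UPG} if it grows polynomially and acts unipotently on $H_1(F;\Z)$. Every polynomially growing element has a UPG power \cite[Corollary~5.7.6]{BFH00}.

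\begin{theorem}[Kudlinska--Valiunas {\cite[\S\S4--5]{KV}}, using {\cite{AM22}}]\label{thm:KV}
Let $M$ be a suspension whose monodromy is UPG and has infinite order. Then $M$ has a non-trivial minimal acylindrical action on a tree. If the growth is at least quadratic, the edge stabilisers can be taken infinite cyclic. If it is linear, the edge stabilisers can be taken free abelian and the vertex stabilisers of the form $F_v\times\Z$.
\end{theorem}

To make these splittings invariant we use trees of cylinders. Let $T$ be a minimal $M$-tree whose edge stabilisers are all isomorphic to $\Z$, or all isomorphic to $\Z^2$. A \emph{cylinder} is the union of all edges whose stabilisers lie in a given commensurability class. Cylinders are subtrees, and two of them share at most one vertex. The stabiliser of a cylinder is the commensurator of any of its edge stabilisers.

The \emph{tree of cylinders} $T_c$ is bipartite. Its vertices are the cylinders $Y$ and the vertices $v$ of $T$ lying in at least two cylinders. There is an edge $(v,Y)$ when $v\in Y$. By \cite[Theorem~1 and \S3]{GLCyl}, $T_c$ depends only on the set of subgroups which are elliptic in $T$. In particular, if that set is invariant under $\Aut(M)$, then $\Aut(M)$ preserves $T_c$.

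\subsection{Cyclic edge groups}

Throughout this subsection and the next, $M$ has rank at least two.

\begin{lemma}\label{lem:mutual}
Let $T$ and $T'$ be non-trivial minimal $M$-trees with cyclic edge stabilisers. Then every edge stabiliser of $T$ is elliptic in $T'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:splitting}, $F$ acts on both trees minimally and cocompactly, with trivial edge stabilisers. The group $M$ acts by conjugation on $F$, and hence on the Cantor set $\partial F$. Fix a Cayley tree for $F$ and a visual metric on $\partial F$.

Let $\varepsilon$ be an oriented edge of either tree, and let $x$ be a vertex of that tree. Let $B(\varepsilon)$ be the set of $g\in F$ such that $gx$ lies in the half-tree into which $\varepsilon$ points. For any vertex $y$, only finitely many $g\in F$ satisfy $\varepsilon\subseteq g[x,y]$. So changing $x$ changes $B(\varepsilon)$ by a finite set, and only finitely many edges of the Cayley tree join $B(\varepsilon)$ to its complement. It follows that the set $D(\varepsilon)\subseteq\partial F$ of accumulation points of $B(\varepsilon)$ is clopen, has complement $D(\ol\varepsilon)$, and satisfies
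\[
D(m\varepsilon)=m\,D(\varepsilon)\qquad(m\in M).
\]
It is non-empty, since $\varepsilon$ lies on the axis of an element of $F$.

A clopen set $D\subseteq\partial F$ is a union of boundaries of complementary components of a finite subtree of the Cayley tree. Hence, as $g$ leaves every finite subset of $F$,
\begin{equation}\label{eq:small}
\min\{\diam gD,\ \diam(\partial F\setminus gD)\}\longrightarrow0.
\end{equation}

Suppose that $s$ fixes an edge $\eta$ of $T$ and is hyperbolic in $T'$. Let $\varepsilon$ be an edge of its axis, pointing in the direction of translation. The edges $s^n\varepsilon$ are distinct and lie in finitely many $F$-orbits, so \eqref{eq:small} applies to the sets $D(s^n\varepsilon)$. For $n\geq0$, their complements contain $D(\ol\varepsilon)$, which has positive diameter. Together with the symmetric argument, this gives
\[
\diam s^nD(\varepsilon)\longrightarrow0,\qquad \diam s^{-n}D(\ol\varepsilon)\longrightarrow0
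\qquad(n\to\infty).
\]
The sets $D(\eta)$ and $D(\ol\eta)$ partition $\partial F$, are $s$-invariant, and are a positive distance apart. For large $n$ the set $s^nD(\varepsilon)$ lies in one of them, and hence so does $D(\varepsilon)$. The same applies to $D(\ol\varepsilon)$. So $D(\varepsilon)$ equals $D(\eta)$ or $D(\ol\eta)$. It is therefore $s$-invariant, which contradicts the first limit.
\end{proof}

Let $\cS$ be the collection of non-trivial minimal $M$-trees with cyclic edge stabilisers in which every subgroup isomorphic to $\Z^2$ is elliptic.

\begin{proposition}\label{prop:cyclic}
If $\cS$ is non-empty, then $\Aut(M)$ preserves a non-trivial minimal acylindrical $M$-tree with cyclic edge stabilisers.
\end{proposition}

\begin{proof}
Choose $T\in\cS$ minimising
\[
c(T)=\sum_v(2\rk F_v-1),
\]
where the sum is over the $F$-orbits of vertices with $F_v\neq1$. We first show that every vertex stabiliser of $T$ is elliptic in every $T'\in\cS$.

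By Lemma~\ref{lem:mutual} and \cite[Proposition~2.2]{GLJSJ}, $T$ has a minimal refinement $\widehat T$ with the following properties. Each edge stabiliser of $\widehat T$ fixes an edge of $T$ or of $T'$. A subgroup is elliptic in $\widehat T$ exactly when it is elliptic in both $T$ and $T'$. Thus $\widehat T\in\cS$.

Suppose that some $F_v\neq1$ is not elliptic in $\widehat T$. Then $F_v$ is a free product of $k$ non-trivial vertex groups and a free group of rank $r$, where $k+2r\geq2$. Its contribution to $c$ drops from $2\rk F_v-1$ to $2\rk F_v-2r-k$. No contribution increases, so this contradicts the choice of $T$. Hence each non-trivial $F_v$ fixes a vertex of $\widehat T$. That vertex is unique, so it is fixed by $M_v$, which normalises $F_v$. If $F_v=1$, then $M_v$ is cyclic and contains an edge stabiliser with finite index, so Lemma~\ref{lem:mutual} applies. In both cases $M_v$ is elliptic in $T'$.

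The collection $\cS$ is closed under twisting the action by automorphisms of $M$. So the set of subgroups elliptic in $T$ is $\Aut(M)$-invariant, and $\Aut(M)$ preserves $T_c$.

Let $Y$ be a cylinder, let $W$ be its stabiliser, and let $\langle s\rangle$ be one of its edge stabilisers. If $w\in W$, then $ws^pw^{-1}=s^q$ for some non-zero $p$ and $q$. Since $\chi(s)\neq0$, we have $p=q$. Thus $\langle w,s^p\rangle$ is either cyclic or $\Z^2$, and in either case $w$ is elliptic in $T$.

If $W\cap F=1$, then $W$ is cyclic and elliptic. Suppose that $W\cap F\neq1$. Each non-trivial element of $W\cap F$ fixes exactly one vertex of $T$. These vertices coincide, as otherwise a product of two such elements would be hyperbolic. The common vertex $v_Y$ is fixed by $W$. So every vertex stabiliser of $T_c$ is elliptic in $T$.

If an edge $(v,Y)$ of $T_c$ has non-cyclic stabiliser $M_v\cap W$, then this stabiliser meets $F$ non-trivially, and so $v=v_Y$. Hence these edges form disjoint stars, each centred at a vertex $v$ of $T$ and having stabiliser $M_v$. Collapse them. The resulting tree $T^*$ is preserved by $\Aut(M)$ and has cyclic edge stabilisers. It is non-trivial, because its vertex stabilisers are elliptic in $T$.

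Finally, the stabiliser of a surviving edge $(v,Y)$ is cyclic and contains the stabiliser of an edge of $Y$. If $g\neq1$ fixes $(v,Y)$, then $\langle g\rangle$ is commensurable with the edge stabilisers of $Y$, so $g$ determines $Y$. All edges of $T^*$ fixed by $g$ therefore share a vertex, and $T^*$ is acylindrical. Its minimal subtree has the required properties.
\end{proof}

\subsection{Edge groups of rank two}

The next statement is a version of the canonical tree of \cite{AM22}. We derive it from acylindricity, in the manner of \cite[\S6.5]{Martino}.

\begin{proposition}\label{prop:abelian}
Let $T$ be a non-trivial minimal acylindrical $M$-tree whose edge stabilisers are isomorphic to $\Z^2$ and whose vertex stabilisers have non-trivial centre. Then $\Aut(M)$ preserves a non-trivial minimal acylindrical tree as in Theorem~\ref{thm:tree}(b). Every edge of this tree joins a vertex of rank one to a vertex of rank at least two.
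\end{proposition}

\begin{proof}
The vertex stabilisers of $T$ are finitely generated and non-cyclic, with non-trivial centre. By Lemma~\ref{lem:acyl}, their images under any automorphism of $M$ are elliptic in $T$. Hence $\Aut(M)$ preserves $T_c$.

Let $W$ be the stabiliser of a cylinder $Y$, and let $e$ be an edge of $Y$. The group $W$ commensurates the infinite cyclic group $M_e\cap F$, so $W\cap F$ is infinite cyclic. Thus $W$ is $\Z^2$ or the Klein bottle group, and it is elliptic in $T$ by Lemma~\ref{lem:acyl}. It follows that $T_c$ is non-trivial and that its edge stabilisers are virtually $\Z^2$.

If $v$ lies in two cylinders, then $M_v$ contains two incommensurable copies of $\Z^2$, so $F_v$ is non-abelian. A non-trivial central element of $M_v$ must then have non-zero height, and so $M_v$ is finite-outer.

The vertices of $T$ which occur along a segment of $T_c$ lie, in the same order, along a segment of $T$. So $T_c$ is acylindrical. We take its minimal subtree.
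\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Choose $k\geq1$ such that the normal subgroup $M_0=F\rtimes\langle t^k\rangle$ has UPG monodromy, and take the $M_0$-tree given by Theorem~\ref{thm:KV}. Subgroups isomorphic to $\Z^2$ are elliptic in it by Lemma~\ref{lem:acyl}. If some edge stabiliser is cyclic, collapse all other orbits of edges and apply Proposition~\ref{prop:cyclic}. Otherwise Proposition~\ref{prop:abelian} applies. In either case we obtain a non-trivial minimal acylindrical $M_0$-tree $T$ which is preserved by $\Aut(M_0)$.

An automorphism of $M_0$ determines its tree automorphism uniquely. So $\Aut(M_0)$ acts on $T$, extending the action of $M_0\cong\Inn(M_0)$. Conjugation $M\to\Aut(M_0)$ then extends the action to $M$. In the first case we subdivide each edge once to avoid inversions. In the second there are none, since the two ends of an edge have different ranks.

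The extended action is acylindrical, because every non-trivial element of $M$ has a non-trivial power in $M_0$. It is preserved by the finite index subgroup of $\Aut(M)$ which preserves $M_0$, since $\alpha\ad_m\alpha^{-1}=\ad_{\alpha(m)}$.

Stabilisers in $M$ are torsion-free finite extensions of those in $M_0$, with the same fibres. In the first case the edge stabilisers are therefore cyclic, and Lemma~\ref{lem:splitting}(iii) gives (a). In the second case we obtain (b).
\end{proof}

\section{Verification for the acylindrical splittings}\label{sec:verification}

We now check the hypotheses of Proposition~\ref{prop:reduction}, one growth type at a time. By Lemma~\ref{lem:noetherian}, we may assume throughout that $\cH$ consists of non-trivial finitely generated subgroups. We write $\Gamma=O(M;\cH,\xi)$.

\subsection{Polynomial monodromy}

\begin{proposition}\label{prop:polynomial}
Suspensions with polynomially growing monodromy are good.
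\end{proposition}

\begin{proof}
We use induction on the rank. By Proposition~\ref{prop:finite-outer}, we may assume that the monodromy has infinite order. Take the tree given by Theorem~\ref{thm:tree}. Its edge stabilisers are virtually abelian, which is hypothesis (ii) of Proposition~\ref{prop:reduction}. Its vertex stabilisers are good, by induction in case (a) and by Proposition~\ref{prop:finite-outer} in case (b). This is hypothesis (iii).

If $M_e$ is cyclic or the Klein bottle group, then $\Out(M_e)$ is finite. Suppose that $M_e\cong\Z^2$, and let $v$ be an endpoint of $e$ for which $M_v$ is finite-outer of rank at least two. Since $M_v/Z(M_v)$ is virtually free, $M_e\cap Z(M_v)$ is infinite cyclic. This subgroup is preserved by $\rho_e(\Gamma^0)$, which is therefore virtually cyclic. So hypothesis (i) holds as well.
\end{proof}

\subsection{Exponential monodromy}

Suppose now that the monodromy of $M$ does not grow polynomially. By Dahmani--Li \cite{DL}, $M$ is hyperbolic relative to a finite, possibly empty, family $\cP$ of proper subgroups; see also \cite{Ghosh,DK}. The members of $\cP$ are the suspensions of the non-trivial maximal polynomially growing subgroups of $F$. Each is a suspension with respect to $\chi$, of positive rank and with polynomially growing monodromy.

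A subgroup of $M$ is \emph{elementary} if it is cyclic or conjugate into a member of $\cP$. Since $M$ is torsion-free, each non-trivial elementary subgroup lies in a unique maximal one, and the maximal ones are malnormal.

The following lemma also follows from Hagen's thickness theorem \cite{Hagen}. We give a short direct proof.

\begin{lemma}\label{lem:peripheral}
The group $\Aut(M)$ permutes the conjugacy classes of the members of $\cP$.
\end{lemma}

\begin{proof}
We show, by induction on rank, that a subgroup $L\leq M$ isomorphic to a suspension with polynomially growing monodromy is elementary. If that suspension is finite-outer, then $L$ has non-trivial centre, and malnormality suffices.

Otherwise $L$ acts on the tree of Theorem~\ref{thm:tree}. The vertex stabilisers are elementary, by induction or by the finite-outer case. Adjacent ones intersect non-trivially, so all of them lie in a single maximal elementary subgroup $E$. They generate a non-trivial normal subgroup of $L$, and so $L\leq E$ by malnormality.

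For $P\in\cP$ and $\alpha\in\Aut(M)$, the non-cyclic group $\alpha(P)$ therefore lies in a conjugate $P'$ of a member of $\cP$. The group $\alpha^{-1}(P')$ is elementary and contains $P$, so it equals $P$.
\end{proof}

The group $M$ is one-ended, as it has an infinite finitely generated normal subgroup of infinite index. So the following applies. Let $\Delta$ be the subgroup of $O(M;\cH,0)$ which preserves the conjugacy class of each member of $\cP$.

\begin{theorem}[Guirardel--Levitt]\label{thm:GL}
There is a minimal $M$-tree $\Tcan$, possibly a point, which is preserved by $\Delta$ and has the following properties.
\begin{enumerate}[(i)]
\item All members of $\cP$ and $\cH$ are elliptic.
\item Every edge joins a vertex with non-elementary stabiliser to a vertex with maximal elementary stabiliser. Distinct vertices of the second kind have distinct stabilisers.
\item Each non-elementary vertex is rigid or quadratically hanging. In the latter case its stabiliser is the fundamental group of a compact hyperbolic surface, and the incident edge stabilisers are cyclic.
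\item If $v$ is rigid, then the subgroup of $\Delta$ acting trivially on $\Tcan/M$ has finite image in $\Out(M_v)$.
\end{enumerate}
\end{theorem}

\begin{proof}[References]
This is the canonical JSJ tree over elementary subgroups relative to $\cP\cup\cH$. See \cite[\S3.3]{GLAut} for (i)--(iii), which we have specialised to torsion-free groups. For (iv), see \cite[Theorem~3.9 and \S4]{GLAut}, in particular Theorem~4.6 there.
\end{proof}

\begin{proposition}\label{prop:exponential}
The suspension $M$ is good.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:peripheral}, $\Gamma\cap\Delta$ has finite index in $\Gamma$. If $\Tcan$ is a point, then it is rigid, because a hyperbolic surface group has no finitely generated normal subgroup with quotient $\Z$. In that case $\Gamma$ is finite. So assume that $\Tcan$ is not a point.

A segment of length three contains two elementary vertices, whose stabilisers intersect trivially. Thus $\Tcan$ is acylindrical. By Lemma~\ref{lem:splitting}(i), $\chi$ is non-zero on every vertex and edge stabiliser.

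There are no quadratically hanging vertices. Indeed, at such a vertex $v$ the incident edge stabilisers would meet $F$ trivially. Then $F_v$ would be a free factor of $F$, and hence a finitely generated normal subgroup of the surface group $M_v$ with quotient $\Z$.

We check the hypotheses of Proposition~\ref{prop:reduction}. Hypothesis (ii) holds because every $H_i$ is elliptic. The stabiliser of an elementary vertex is either conjugate to a member of $\cP$ or cyclic of non-zero height. It is good by Proposition~\ref{prop:polynomial}.

Now let $e$ join a rigid vertex $v$ to an elementary vertex $w$. The group $\rho_v(\Gamma^0)$ is finite by Theorem~\ref{thm:GL}(iv). Malnormality gives
\[
C_{M_v}(M_e)\leq M_v\cap M_w=M_e,
\]
so this centraliser is abelian. This proves hypothesis (iii).

Finally, an element of $\ker\rho_v$ has a representative which is the identity on $M_v$ and whose tree automorphism fixes $v$. This representative preserves $M_w$, the maximal elementary subgroup containing $M_e$. By Theorem~\ref{thm:GL}(ii), the tree automorphism fixes $w$, and hence $e$. Thus $\ker\rho_v\leq\ker\rho_e$, and $\rho_e(\Gamma^0)$ is finite. This is hypothesis (i).
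\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Propositions~\ref{prop:polynomial} and~\ref{prop:exponential}.
\end{proof}

Let $H\leq M$ and $\xi\in\{0,\chi\}$. Each element of $A(M,M/H,\xi)$ has a unique representative with $a(H)=1$. Hence
\begin{equation}\label{eq:pointwise}
A(M,M/H,\xi)\cong\{\alpha\in\Aut(M)\ :\ \xi\circ\alpha=\xi,\ \alpha|_H=\id\}.
\end{equation}
This group is of type $\Finf$ by Theorem~\ref{thm:main} and Lemmas~\ref{lem:tame} and~\ref{lem:heights}(iii).

\begin{proof}[Proof of Theorem~\ref{thm:out}]
We have $\Out(M)=O(M;\emptyset,0)$. For $\Aut(M)$, take $H=1$ and $\xi=0$ in \eqref{eq:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centralisers}]
We may assume that $F$ has rank at least two, and hence trivial centre. An automorphism of $M=F\rtimes_\phi\Z$ preserving $\chi$ is given by an automorphism $\gamma$ of $F$ and an assignment $t\mapsto ut$, where $u\in F$ satisfies
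\[
\gamma\phi\gamma^{-1}=\ad_u\phi.
\]
Such a $u$ exists exactly when the outer class of $\gamma$ centralises $\Phi$, and it is then unique. So restriction to $F$ identifies the group of automorphisms preserving $\chi$ with the preimage of $C_{\Out(F)}(\Phi)$ in $\Aut(F)$. It identifies $\Inn(M)$ with the preimage of $\langle\Phi\rangle$. We obtain an exact sequence
\begin{equation}\label{eq:central}
1\longrightarrow\langle\Phi\rangle\longrightarrow C_{\Out(F)}(\Phi)\longrightarrow O(M;\emptyset,\chi)\longrightarrow1.
\end{equation}
By Theorem~\ref{thm:main}, $C_{\Out(F)}(\Phi)$ is of type $\Finf$.

Moreover, $u=1$ exactly when $\gamma$ commutes with $\phi$. So $C_{\Aut(F)}(\phi)$ is the group \eqref{eq:pointwise} with $H=\langle t\rangle$ and $\xi=\chi$.
\end{proof}

\begin{corollary}\label{cor:extra}
Let $\Phi\in\Out(F)$.
\begin{enumerate}[(i)]
\item For every finite family $\cK$ of subgroups of $F$, the group $C_{\Out(F)}(\Phi)\cap O(F;\cK,0)$ is of type $\Finf$.
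\item This group, and in particular $C_{\Out(F)}(\Phi)$ itself, has a finitely presented subgroup of finite index which is of type FP.
\end{enumerate}
\end{corollary}

\begin{proof}
Again assume that $F$ has rank at least two. The surjection in \eqref{eq:central} maps the group in (i) onto $O(M;\cK,\chi)$, with cyclic kernel. This proves (i). The group $\Out(F)$ has finite virtual cohomological dimension \cite{CV}, and a group of type $\Finf$ and of finite cohomological dimension is of type FP \cite[VIII.6]{Brown}. This proves (ii).
\end{proof}

\end{document}
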